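\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Subgroup membership in right-angled Artin groups\\ and braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We use special colorings to show that the right-angled Artin group of a cycle of length at least five contains a finitely generated subgroup whose membership problem is undecidable. It follows that a right-angled Artin group has decidable subgroup membership problem if and only if its graph is chordal. We also settle the case of the braid group on four strands, and we determine all the Artin groups for which the problem is decidable.
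\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group and $H \leq G$ a subgroup. The \emph{membership problem for $H$} asks to recognise, among the words in the generators of $G$, those which represent elements of $H$. We say that $G$ has \emph{decidable subgroup membership problem} if a single algorithm does this when a finite generating set of $H$ is part of the input. One fixed finitely generated subgroup with undecidable membership problem is enough to rule this out, for $G$ and for every finitely generated group containing $G$.

The classical obstruction is due to Mihailova \cite{Mih}: the product of free groups $\F_2 \times \F_2$ contains such a subgroup. This product is the right-angled Artin group $A(C_4)$ of the cycle of length four, so the obstruction applies to $A(\Delta)$ whenever the graph $\Delta$ has an induced square. In the other direction, Kapovich, Weidmann and Myasnikov \cite{KWM} proved that the problem is decidable in $A(\Delta)$ if $\Delta$ is \emph{chordal}, that is, has no induced cycle of length at least four. These results leave out the groups $A(C_n)$ for $n \geq 5$, which do not contain $\F_2 \times \F_2$ \cite{Kam}. To our knowledge the problem has remained open for all of them, starting with the pentagon; see \cite{LS, Loh, GNB} for discussions.

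Neighbouring questions are better understood. Membership in submonoids and in rational subsets was classified for right-angled Artin groups by Lohrey and Steinberg \cite{LS}, and for all Artin groups by Gray and Nyberg-Brodda \cite{GNB}. These problems are already undecidable for the path on four vertices, which is chordal, so their undecidability does not pass to subgroups. The Rips construction of Haglund and Wise \cite{HW} gives hyperbolic subgroups of right-angled Artin groups with undecidable subgroup membership problem, but it does not allow one to prescribe the graph.

Our main result treats all the remaining cycles.

\begin{thm}\label{intro:cycle}
For every $n \geq 5$, the group $A(C_n)$ contains a finitely generated subgroup whose membership problem is undecidable. Moreover, no algorithm decides whether a finite subset of $A(C_n)$ generates the whole group, or whether it generates a subgroup of finite index.
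\end{thm}

This completes the classification in the right-angled case.

\begin{thm}\label{intro:raag}
Let $\Delta$ be a finite graph. The subgroup membership problem is decidable in $A(\Delta)$ if and only if $\Delta$ is chordal.
\end{thm}

Next, we consider the classical braid groups $B_n$. Makanina \cite{Mak} proved undecidability for $n \geq 5$ by embedding $\F_2 \times \F_2$, and the problem is decidable for $n \leq 3$. The group $B_4$ does not contain $\F_2 \times \F_2$ \cite{Aki}, and it is the case left open in \cite{GNB}.

\begin{thm}\label{intro:braid}
Each of the following groups contains a finitely generated subgroup whose membership problem is undecidable: the braid group $B_4$, the group $\mathrm{Aut}(\F_2)$, and the mapping class groups of the five-punctured sphere and of the twice-punctured torus.
\end{thm}

Finally, we deal with arbitrary Artin groups. Call an edge of the defining graph \emph{large} if its label is at least three.

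\begin{thm}\label{intro:artin}
The Artin group of a finite labelled graph $\Lambda$ has decidable subgroup membership problem if and only if
\begin{itemize}
\item $\Lambda$ is chordal;
\item every complete subgraph contains at most one large edge;
\item and every large edge lies in a unique maximal complete subgraph.
\end{itemize}
Otherwise, it contains a finitely generated subgroup whose membership problem is undecidable.
\end{thm}

By the work of Droms, Gordon and Wise \cite{Dro, Gor, Wis}, these three conditions characterise the coherent Artin groups. So an Artin group has decidable subgroup membership problem exactly when it is coherent.

Our tool is Genevois' formalism of \emph{special colorings} \cite{GenRH}. He applied it in \cite{GenGBG} to configuration spaces of graphs, where many hyperplanes may share one color. The fundamental group then embeds into a right-angled Artin group whose graph is smaller than the crossing graph, and its elements are described by \emph{legal words}. We start instead from the graph of colors $C_n$, and build an infinite complex colored by it in which the legality of certain words depends on the halting of a machine. The fundamental group of this complex is nevertheless finitely generated, because its squares propagate finitely many loops to all the others.

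Some other ingredients have precedents. Counter machines are also the source of undecidability in \cite{LS}, and their encoding by affine maps is due to Minsky and Conway \cite{Min, Con}. Propagating generators across squares is familiar from the groups of Bestvina and Brady \cite{BB}. Our complexes are analogous to the completions of Dani and Levcovitz \cite{DL}.

Theorem \ref{intro:cycle} uses only the solution of the word problem in right-angled Artin groups and the existence of a register machine with undecidable halting problem. The results quoted for the other theorems are stated where they are needed. Section \ref{section:questions} collects some questions.

\section{Preliminaries}

\subsection{Right-angled Artin groups}

\noindent
Let $\Delta$ be a finite simple graph. The group $A(\Delta)$ is generated by the vertices of $\Delta$, with the relations that adjacent vertices commute. We call the vertices \emph{colors}, and a \emph{letter} is a color or the inverse of a color. If $\Delta'$ is an induced subgraph, then $A(\Delta')$ is a retract of $A(\Delta)$. In particular, two distinct non-adjacent colors generate a free retract.

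A \emph{cancellation} deletes a subword $\alpha \alpha^{-1}$, where $\alpha$ is a letter. A \emph{commutation} exchanges two consecutive letters whose colors are adjacent. A word is \emph{reduced} if no shorter word represents the same element. We use the standard solution of the word problem \cite{Gre}.

\begin{fact}\label{fact:reduced}
If $w$ and $w'$ represent the same element of $A(\Delta)$ and $w'$ is reduced, then $w$ can be transformed into $w'$ by cancellations and commutations.
\end{fact}

\subsection{Special colorings}

\noindent
A special coloring of a cube complex, in the sense of \cite{GenRH, GenGBG}, labels the oriented hyperplanes by letters, compatibly with inversion. Transverse hyperplanes must have adjacent colors. Two edges issuing from the same vertex must have distinct labels, and they must span a square if their colors are adjacent. All we need is recorded by the colored one-skeleton, so we work with the following version of the definition.

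\begin{definition}
A \emph{special $\Delta$-graph} is a set $\Omega$ together with, for each color $c$, a bijection $x \mapsto x \cdot c$ between two subsets of $\Omega$. The letter $c^{-1}$ acts by the inverse bijection, and words act letter by letter whenever this is defined. We require the following condition.
\begin{itemize}
\item[(S)] Let $\alpha, \beta$ be letters with adjacent colors. If $x \cdot \alpha$ and $x \cdot \beta$ are defined, then $x \cdot \alpha\beta$ and $x \cdot \beta\alpha$ are defined and equal.
\end{itemize}
An \emph{edge of color $c$} is a pair $(x,c)$ such that $x \cdot c$ is defined. A word $w$ is \emph{$x$-legal} if $x \cdot w$ is defined, and \emph{closed at $x$} if moreover $x \cdot w = x$.
\end{definition}

\noindent
Filling in the cubes provided by (S) gives a cube complex with a special coloring. Fix a basepoint $o \in \Omega$, and let $H(\Omega,o) \leq A(\Delta)$ denote the subgroup of the elements represented by words closed at $o$. By \cite[Theorem 4.1]{GenRH} it is isomorphic to the fundamental group of this complex. The next lemma is essentially \cite[Lemma 4.2]{GenRH}; we include its proof.

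\begin{lemma}\label{lem:legal}
A reduced word represents an element of $H(\Omega,o)$ if and only if it is closed at $o$.
\end{lemma}

\begin{proof}
By Fact \ref{fact:reduced}, it suffices to show that cancellations and commutations turn closed words into closed words. This is clear for cancellations. Let $\alpha,\beta$ have adjacent colors and suppose that $y \cdot \alpha \beta$ is defined. Both $\alpha^{-1}$ and $\beta$ are defined at $y \cdot \alpha$. So (S) shows that $y \cdot \beta$ and $(y \cdot \alpha\beta) \cdot \alpha^{-1}$ are defined and equal. Hence $y \cdot \beta \alpha = y \cdot \alpha \beta$.
\end{proof}

\noindent
Now suppose that, for every $x \in \Omega$, we have chosen an $o$-legal word $\tau_x$ with $o \cdot \tau_x = x$, the word $\tau_o$ being empty. To an edge $(x,c)$ we associate the element
$$\gamma(x,c) = \tau_x \, c \, \tau_{x \cdot c}^{-1} \in H(\Omega,o).$$
A word closed at $o$ represents the product of the elements $\gamma(x,c)^{\pm 1}$ read along its path. So these elements generate $H(\Omega,o)$.

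\begin{lemma}\label{lem:propagate}
Let $c,c'$ be adjacent colors, and let $K \leq A(\Delta)$ be a subgroup containing the elements associated to all the edges of color $c'$. If $x \cdot c$ and $x \cdot c'$ are defined, then $\gamma(x,c) \in K$ if and only if $\gamma(x \cdot c', c) \in K$.
\end{lemma}

\begin{proof}
Set $y = x \cdot cc' = x \cdot c'c$. Since $c$ and $c'$ commute in $A(\Delta)$, we have
$$\gamma(x,c) \, \gamma(x \cdot c, c') = \tau_x \, cc' \, \tau_y^{-1} = \gamma(x,c') \, \gamma(x \cdot c', c).$$
The two factors of color $c'$ belong to $K$.
\end{proof}

\section{Affine systems and their colorings}\label{section:construction}

\noindent
In this section we attach a finitely generated subgroup of $A(C_n)$ to every equivalence relation of the following kind.

\begin{definition}
An \emph{affine system} consists of an integer $h$ and of finitely many quadruples of integers $(p_i,r_i,q_i,s_i)$, $1 \leq i \leq k$, with $k \geq 1$ and $p_i,q_i \geq 1$. We denote by $\sim$ the equivalence relation on $\Z$ generated by the \emph{rules}
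$$p_i t + r_i \sim q_i t + s_i \qquad (1 \leq i \leq k, \ t \in \Z),$$
and by $D \subset \Z$ the class of $h$.
\end{definition}

\noindent
Fix an affine system and an integer $n \geq 5$. Set $m = n-3 \geq 2$, and name the vertices of $C_n$, in cyclic order,
$$z, \ u, \ a_1, \ldots, a_m, \ v.$$
We write $b = a_m$. Define positive integers $d_0, \ldots, d_{2k}$ by
$$d_0 = 1, \qquad d_{2i-1} = p_i, \qquad d_{2i} = q_i.$$
Let $H \leq A(C_n)$ be the subgroup generated by the following finite list:
\begin{equation}\label{eq:gens}
\begin{array}{ll}
v^{2k+1}, & \\[2pt]
v^j a_1 b^{-d_j} v^{-j} & (0 \leq j \leq 2k), \\[2pt]
v^j a_l b^{-1} v^{-j} & (0 \leq j \leq 2k, \ 1 < l < m), \\[2pt]
v^{2i-1} b^{r_i} u \, b^{-s_i} v^{-2i} & (1 \leq i \leq k), \\[2pt]
b^h z b^{-h}. &
\end{array}
\end{equation}

\begin{prop}\label{prop:main}
For every $N \in \Z$, the element $b^N z b^{-N}$ belongs to $H$ if and only if $N \in D$.
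\end{prop}

\begin{proof}
Set $\Omega = \Z/(2k+1)\Z \times \Z$ and $o = (0,0)$. We represent the first coordinate by an integer $0 \leq j \leq 2k$, and call $\{j\} \times \Z$ the \emph{$j$th line}. The colors act as follows:
$$\begin{array}{rcll}
(j,N) \cdot a_1 & = & (j, N + d_j), & \\[2pt]
(j,N) \cdot a_l & = & (j,N+1) & \text{for } 2 \leq l \leq m, \\[2pt]
(j,N) \cdot v & = & (j+1,N), & \\[2pt]
(2i-1, p_i t + r_i) \cdot u & = & (2i, q_i t + s_i) & \text{for } 1 \leq i \leq k, \ t \in \Z, \\[2pt]
(j,N) \cdot z & = & (j,N) & \text{for } N \in D.
\end{array}$$
The colors $u$ and $z$ are undefined elsewhere. All these maps are injective, and $v, a_1, \ldots, a_m$ are permutations of $\Omega$.

\begin{claim}\label{claim:special}
$\Omega$ is a special $C_n$-graph.
\end{claim}

\noindent
Condition (S) holds for a pair of colors as soon as one of them is a permutation which preserves the domain and the image of the other and commutes with it. This covers all the edges of $C_n$ but one.
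\begin{itemize}
\item The colors $a_l$ and $a_{l+1}$ act by translations on each line, so they commute.
\item Since $m \geq 2$, the color $a_m$ translates every line by $1$, so it commutes with $v$.
\item The color $a_1$ translates the $(2i-1)$th line by $p_i$ and the $(2i)$th line by $q_i$. On both sides of the formula defining $u$, it replaces $t$ with $t+1$. So it preserves the domain and the image of $u$, and commutes with $u$.
\item The color $z$ is the identity of $\Omega_D = \Z/(2k+1)\Z \times D$, and $v$ preserves this set.
\end{itemize}
It remains to consider $z$ and $u$. The second coordinates of the two endpoints of an edge of color $u$ are equivalent under $\sim$. So if one endpoint lies in $\Omega_D$ then so does the other, and $z$ fixes both. This gives (S) and proves the claim.

\begin{claim}\label{claim:fg}
$H = H(\Omega,o)$.
\end{claim}

\noindent
For $x = (j,N)$, choose $\tau_x = v^j b^N$. The elements listed in \eqref{eq:gens} are then associated, in order, to the edges
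$$((2k,0),v), \quad ((j,0),a_1), \quad ((j,0),a_l), \quad ((2i-1,r_i),u), \quad ((0,h),z).$$
Hence $H \leq H(\Omega,o)$. Call an edge \emph{good} if its associated element lies in $H$. We must show that every edge is good, which we do one color at a time.

The element associated to an edge of color $b$ is trivial. Because $b$ and $v$ commute, the element associated to $((j,N),v)$ is trivial if $j<2k$, and equals $v^{2k+1}$ if $j = 2k$. So the edges of colors $b = a_m$ and $v$ are good.

Let $1 \leq l < m$, and suppose that the edges of color $a_{l+1}$ are good. Each line contains a good edge of color $a_l$, by \eqref{eq:gens}, and $a_{l+1}$ translates each line by $1$. By Lemma \ref{lem:propagate}, all the edges of color $a_l$ are good. By descending induction, this holds for every $l$.

For each $i$, the edge of color $u$ starting at $(2i-1,r_i)$ is good. The powers of $a_1$ act transitively on $\{ (2i-1, p_it+r_i) \mid t \in \Z \}$. So Lemma \ref{lem:propagate}, with $c=u$ and $c'=a_1$, shows that all the edges of color $u$ are good.

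Finally, any two points of $\Omega_D$ are joined by a path in $\Omega_D$ with colors $u$ and $v$. Indeed, $v$ connects the points with a given second coordinate, $u$ realises every instance of every rule, and $D$ is a single equivalence class. The edge of color $z$ at $(0,h)$ is good, and $z$ is adjacent to both $u$ and $v$. Applying Lemma \ref{lem:propagate} along these paths, we find that all the edges of color $z$ are good. This proves the claim.

\medskip \noindent
The colors $b$ and $z$ are not adjacent, so the word $b^N z b^{-N}$ is reduced. By Claim~\ref{claim:fg} and Lemma \ref{lem:legal}, it represents an element of $H$ if and only if it is closed at $o$. As $o \cdot b^N = (0,N)$, this happens exactly when $z$ is defined at $(0,N)$, that is, when $N \in D$.
\end{proof}

\begin{ex}
Take $n=5$ and write $a = a_1$. Consider the rules $2t \sim t$ and $2t+1 \sim 3t+2$, with $h=1$. The subgroup $H \leq A(C_5)$ is generated by the nine elements
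\begin{gather*}
v^5, \quad ab^{-1}, \quad vab^{-2}v^{-1}, \quad v^2ab^{-1}v^{-2}, \quad v^3ab^{-2}v^{-3}, \quad v^4ab^{-3}v^{-4}, \\
vuv^{-2}, \quad v^3bub^{-2}v^{-4}, \quad bzb^{-1}.
\end{gather*}
By Proposition \ref{prop:main}, the $3x+1$ conjecture is equivalent to the statement that $b^Nzb^{-N} \in H$ for every $N \geq 1$.
\end{ex}

\noindent
Adding two generators makes the alternative much coarser. For $N \in \Z$, set $g_N = b^N z$ and
$$H_N = \left\langle H, \ g_N \, a_1 \, g_N^{-1}, \ g_N \, b v^{-1} \, g_N^{-1} \right\rangle.$$

\begin{prop}\label{prop:generation}
If $N \in D$, then $H_N = A(C_n)$. If $N \notin D$, then $H_N$ has infinite index in $A(C_n)$.
\end{prop}

\begin{proof}
Suppose that $N \in D$, and set $K = b^{-N} H_N b^N$. By Claim \ref{claim:fg}, $K$ contains the elements represented by words closed at $(0,N)$. These include $z$ and, since $d_0=1$, all the $a_l b^{-1}$. The group $K$ also contains $z a_1 z^{-1}$ and $z b v^{-1} z^{-1}$, hence $a_1$ and $bv^{-1}$. It follows that $K$ contains $b$, all the $a_l$, and $v$. In particular $K = H_N$. Finally, the generator $v b^{r_1} u b^{-s_1} v^{-2}$ of $H$ shows that $u \in K$. So $H_N = A(C_n)$.

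Now suppose that $N \notin D$. Let $\Sigma \subset \Omega$ be the set of the points whose second coordinate is equivalent to $N$. It is disjoint from $\Omega_D$, and it is stable under $u^{\pm 1}$ and $v^{\pm 1}$ wherever these are defined. Let $\Sigma' = \{ x' \mid x \in \Sigma\}$ be a new copy of $\Sigma$. Extend the action of the colors to $\Omega' = \Omega \sqcup \Sigma'$ by setting, for $x \in \Sigma$,
\begin{gather*}
x \cdot z = x', \qquad x' \cdot v = (x \cdot v)', \qquad x' \cdot u = (x \cdot u)' \ \text{ if $x \cdot u$ is defined}, \\
x' \cdot a_1 = x', \qquad x' \cdot a_l = x' \cdot v \quad (2 \leq l \leq m).
\end{gather*}
All the colors remain injective. The new edges of color $z$ form an isomorphism from $\Sigma$ to $\Sigma'$ for the colors $u$ and $v$, so (S) still holds for the pairs $\{z,u\}$ and $\{z,v\}$. On $\Sigma'$, the color $a_1$ is the identity and $a_2, \ldots, a_m, v$ are one and the same permutation, so (S) holds for the other pairs too. Thus $\Omega'$ is a special $C_n$-graph.

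The words \eqref{eq:gens} are still closed at $o$. So are the two additional generators of $H_N$, because $o \cdot g_N = (0,N)'$ and both $a_1$ and $bv^{-1}$ fix $\Sigma'$ pointwise. Hence $H_N \leq H(\Omega',o)$. For $t \neq 0$, the word $b^t$ is reduced and is not closed at $o$. By Lemma \ref{lem:legal}, $H_N \cap \langle b \rangle$ is trivial, so $H_N$ has infinite index.
\end{proof}

\section{Membership problems}

\subsection{Right-angled Artin groups}

\noindent
We now prove Theorems \ref{intro:cycle} and \ref{intro:raag}. All that is missing is a suitable affine system, which the encoding of Minsky and Conway \cite{Min, Con} provides.

\begin{lemma}\label{lem:machine}
There is an affine system for which the set $D$ is not recursive.
\end{lemma}

\begin{proof}
We use register machines. Such a machine has finitely many registers, each holding a non-negative integer, and states $0, \ldots, E-1$. The state $1$ is initial and the state $0$ is the halting state. Each state $\sigma \neq 0$ carries one instruction, of one of two types:
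\begin{itemize}
\item[(I)] increase a given register by one and go to a state $\sigma'$;
\item[(II)] if a given register is non-zero, decrease it by one and go to a state $\sigma'$; otherwise go to a state $\sigma''$.
\end{itemize}
By \cite{Min}, we can fix a machine for which the set of the inputs $e \geq 0$ leading to a halt is not recursive. Here the input is placed in the first register and the other registers start at zero. By adding instructions of type (II), we may assume that the machine empties all its registers before halting.

Assign distinct primes $\pi_1 = 2, \pi_2, \ldots$ to the registers. Encode the configuration with state $\sigma$ and register values $c_1,c_2, \ldots$ by the integer $E \prod_\rho \pi_\rho^{c_\rho} + \sigma$. Let $\sigma \neq 0$, and let $\pi$ be the prime of the register used by its instruction. For an instruction of type (I), introduce the rule
$$Et + \sigma \longmapsto E\pi t + \sigma'.$$
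For an instruction of type (II), introduce the rules
$$E\pi t + \sigma \longmapsto Et + \sigma', \qquad E \pi t + Er + \sigma \longmapsto E \pi t + Er + \sigma'' \quad (1 \leq r < \pi).$$
As $t$ ranges over $\Z$, the left-hand sides partition $\Z \setminus E\Z$. So the rules define a map $f : \Z \setminus E\Z \to \Z$. On codes of configurations, $f$ performs one step of the machine. Take the affine system given by these rules, with $h = E$, the code of the halting configuration with empty registers.

Let $D'$ be the set of the integers $N$ such that $f^j(N) = E$ for some $j \geq 0$. Clearly $E \in D' \subset D$. If $f(N)$ is defined then $N \neq E$, so $N \in D'$ if and only if $f(N) \in D'$. Hence $D'$ is a union of equivalence classes, and $D' = D$. Therefore $2^eE+1 \in D$ if and only if the machine halts on the input $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:cycle}.]
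Apply Section \ref{section:construction} to the system given by Lemma \ref{lem:machine}. By Proposition \ref{prop:main}, a solution to the membership problem for the finitely generated subgroup $H$ would decide membership in $D$. Next, a finite generating set of $H_N$ can be written down from $N$. By Proposition \ref{prop:generation}, an algorithm recognising either generating sets of $A(C_n)$ or generating sets of finite-index subgroups would also decide membership in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:raag}.]
If $\Delta$ is chordal, the problem is decidable by \cite{KWM}. Otherwise, $A(\Delta)$ contains $A(C_n)$ for some $n \geq 4$. We conclude by Mihailova's theorem \cite{Mih} if $n=4$, and by Theorem \ref{intro:cycle} if $n \geq 5$.
\end{proof}

\begin{remark}
The word problem is decidable in $A(C_n)$. So the distortion of the subgroup $H$ is not bounded by any recursive function, since such a bound would reduce membership to a finite search.
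\end{remark}

\subsection{Braid groups and mapping class groups}

\noindent
To prove Theorem \ref{intro:braid}, it is enough to embed $A(C_5)$ into each of the four groups. These embeddings are known, and we recall how they follow from a theorem of Koberda.

\begin{thm}[\cite{Kob}]\label{thm:koberda}
Consider finitely many pairwise non-isotopic essential simple closed curves in a punctured surface of negative Euler characteristic. Let $\Delta$ be the graph whose vertices are these curves, two of them being adjacent when they can be made disjoint. Then sufficiently high powers of the corresponding Dehn twists generate a copy of $A(\Delta)$ in the mapping class group.
\end{thm}

\begin{proof}[Proof of Theorem \ref{intro:braid}.]
View $B_4$ as the mapping class group of a disc with four aligned punctures $1,2,3,4$. Consider the round curves surrounding the sets
$$\{1,2\}, \quad \{1,2,3\}, \quad \{2,3\}, \quad \{2,3,4\}, \quad \{3,4\}.$$
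Two of them can be made disjoint exactly when the sets are nested or disjoint, that is, when they are cyclically consecutive in this list. Powers of the five Dehn twists therefore define a morphism $A(C_5) \to B_4$.

Capping the boundary with a punctured disc identifies the quotient of $B_4$ by its centre with a subgroup of the mapping class group of the five-punctured sphere. By Theorem \ref{thm:koberda}, the composition $A(C_5) \to B_4/Z(B_4)$ is injective when the powers are high enough. This embeds $A(C_5)$ into $B_4$ and into the mapping class group of the five-punctured sphere.

The group $B_4/Z(B_4)$ is isomorphic to the subgroup $\mathrm{Aut}^+(\F_2)$ of index two in $\mathrm{Aut}(\F_2)$ \cite{DFG}. By the Birman exact sequence and the Dehn--Nielsen--Baer theorem, $\mathrm{Aut}^+(\F_2)$ is also the pure mapping class group of the twice-punctured torus. So all four groups contain $A(C_5)$, and Theorem \ref{intro:cycle} applies.
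\end{proof}

\subsection{Artin groups}

\noindent
Let $\Lambda$ be a finite simple graph whose edges are labelled by integers at least two. The \emph{Artin group} $G(\Lambda)$ is generated by the vertices, with a relation $xyx\cdots = yxy \cdots$, each side of length $\mu$, for each edge $xy$ labelled $\mu$. By a theorem of van der Lek \cite{vdL}, the Artin group of an induced subgraph embeds into $G(\Lambda)$ in the natural way. The Artin group $G_\mu$ of a single large edge has infinite cyclic centre, and its central quotient is virtually free and not virtually cyclic. In particular $G_\mu$ contains $\F_2$.

This section is dedicated to Theorem \ref{intro:artin}. For undecidability, we use a result of Jankiewicz and Schreve. They proved the generalised Tits conjecture for two-dimensional Artin groups and for the spherical types other than $E_6$, $E_7$, $E_8$. We only need the following special case.

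\begin{thm}[\cite{JS}]\label{thm:JS}
Suppose that $\Lambda$ is a cycle of length at least four, or a triangle with at least two large edges. Let $\Lambda'$ be obtained by subdividing each large edge once. Then $A(\Lambda')$ embeds into $G(\Lambda)$.
\end{thm}

\noindent
Indeed, $G(\Lambda)$ is then two-dimensional or of type $A_3$, $B_3$ or $H_3$. The embedding is given by suitable powers of the standard generators and of the generators of the centres of the large edge subgroups.

For decidability, we use the combination theorem for benign graphs of groups, which we state for abelian edge groups.

\begin{thm}[{\cite[Section 5]{KWM}}]\label{thm:KWM}
Let $G$ be the fundamental group of a finite graph of finitely generated groups with abelian edge groups. Suppose that each vertex group $P$ has decidable subgroup membership problem. Suppose also that, for each edge group $C \leq P$, there are algorithms which, given generators of a finitely generated subgroup $K \leq P$ and an element $g \in P$,
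\begin{itemize}
\item compute a finite generating set of $K \cap C$;
\item decide whether $K \cap gC$ is empty, and find an element of it if it is not.
\end{itemize}
Then $G$ has decidable subgroup membership problem.
\end{thm}

\begin{lemma}\label{lem:benign}
Let $P$ be $\Z^r$ or $G_\mu \times \Z^r$, and let $C \leq P$ be a finitely generated abelian subgroup. Then the two algorithms of Theorem \ref{thm:KWM} exist. Moreover, $P$ has decidable subgroup membership problem.
\end{lemma}

\begin{proof}
Let $Z$ be the centre of $P$, and denote images in $P/Z$ by a bar. The group $P/Z$ is virtually free. By Stallings' foldings, we can compute there presentations of finitely generated subgroups and generators of their intersections, and we can decide whether two cosets of such subgroups meet. The group $CZ$ is finitely generated abelian. Since the word problem is decidable in $P$, any element known to lie in $CZ$ can be written in fixed generators of $CZ$ by a search.

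Compute a presentation of $\overline{K}$ on the given generators of $K$. Its relators, evaluated in $P$, normally generate $K \cap Z$ in $K$. They are central, so they generate $K \cap Z$. Now compute generators of $\overline{K} \cap \overline{C}$ and lift them to $K$. Together with the generators of $K \cap Z$, these lifts generate $K \cap CZ$. Linear algebra in $CZ$ then gives generators of $K \cap C$.

Next, decide whether $\overline{K}$ meets $\overline{g}\,\overline{C}$. If it does not, then $K \cap gC$ is empty. If it does, find $y \in K \cap gCZ$, so that $K \cap gCZ = y(K \cap CZ)$. Then $K$ meets $gC$ if and only if $g^{-1}y \in C \, (K \cap CZ)$. This is a linear problem in $CZ$, and a solution provides an element of $K \cap gC$. Taking $C$ trivial proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:artin}.]
Suppose first that one of the three conditions fails. By Mihailova's theorem and Theorem \ref{intro:cycle}, it suffices to embed $A(C_n)$ into $G(\Lambda)$ for some $n \geq 4$.

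If $\Lambda$ has an induced cycle of length at least four, or a triangle with at least two large edges, then Theorem \ref{thm:JS} provides such an embedding. So assume that neither occurs. If a complete subgraph contains two large edges, then they are disjoint and the four edges between them are labelled $2$. In this case $G(\Lambda)$ contains a product $G_\mu \times G_{\mu'}$, hence $\F_2 \times \F_2$.

The remaining case is that the first two conditions hold and some large edge lies in two maximal complete subgraphs. Their union is not complete, so there are two non-adjacent vertices, each joined to both endpoints of the large edge. By the second condition, these four edges are labelled $2$. So $G(\Lambda)$ contains $G_\mu \times \F_2$, and again $\F_2 \times \F_2$.

Conversely, suppose that the three conditions hold. Since $\Lambda$ is chordal, its maximal complete subgraphs are the vertices of a tree in which those containing any given vertex of $\Lambda$ span a subtree \cite{Gav}. Comparing presentations, $G(\Lambda)$ is the fundamental group of a tree of groups. The vertex groups are the Artin groups of the maximal complete subgraphs, and the edge groups are the Artin groups of the intersections of adjacent ones. By the second condition, each vertex group has the form $\Z^r$ or $G_\mu \times \Z^r$. By the third, the intersections contain no large edge, so the edge groups are free abelian. Lemma \ref{lem:benign} and Theorem \ref{thm:KWM} conclude the proof.
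\end{proof}

\section{Open questions}\label{section:questions}

\noindent
Our construction controls the generators of $H$ but not its relations.

\begin{question}
Does $A(C_5)$ contain a finitely presented subgroup whose membership problem is undecidable?
\end{question}

\noindent
The coloring in Section \ref{section:construction} uses the free abelian subgroups of $A(C_n)$ to perform multiplications. It therefore says nothing about hyperbolic groups, many of which occur in the next two families.

\begin{question}
Which right-angled Coxeter groups, and which graph braid groups, have decidable subgroup membership problem? Are they exactly the coherent ones?
\end{question}

\noindent
Mihailova's theorem shows that the problem is undecidable in $\mathrm{SL}_4(\Z)$. By Theorem~\ref{intro:cycle}, a positive answer to our last question would give undecidability for rational matrices of size three.

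\begin{question}
Does $A(C_n)$ embed into $\mathrm{GL}_3(\mathbb{Q})$ for some $n \geq 5$?
\end{question}

\end{document}
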